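\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsubsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tr}{\on{tr}}
\newcommand{\Hpar}{H^1_{\mathrm{par}}}

\begin{document}

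\title[Rigid $G$-local systems in arbitrary characteristic]{Motivic realization of rigid $G$-local systems on curves\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group. We show that an irreducible cohomologically rigid $\ell$-adic $G$-local system on a curve, with quasi-unipotent local monodromy and finite order abelianization, is motivic. The ground field is any algebraically closed field, and wild ramification is allowed. Over the complex numbers this is a theorem of F\ae rgeman, for which we obtain an unconditional proof.

The argument uses the Langlands correspondence for $GL_n$ over function fields, through a trace formula weighted so that only rigid local systems contribute. We also prove a finiteness theorem for wildly ramified rigid local systems, using crystalline companions.
\end{abstract}

\maketitle
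\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivic local systems}

\subsubsection{} A conjecture of Simpson \cite{Sim} predicts that rigid local systems come from geometry. Katz \cite{Kat96} established this for tame $GL_n$-local systems on the punctured line, in every characteristic. F\ae rgeman \cite{Fae} treated all reductive groups over $\bC$ by means of de Rham geometric Langlands. The purpose of this paper is to treat all groups, all characteristics and all ramification at once.

\subsubsection{} Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$. Let $X$ be a smooth projective connected curve over $k$, and let $j:U=X-S\to X$ be a dense open subset. A semisimple $\Ql$-local system on $U$ is \emph{motivic} if each of its irreducible summands is, over a dense open subset, a direct summand of $R^if_*\Ql$ for some smooth projective morphism $f$.

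Let $G$ be a connected reductive group and $\sigma:\pi_1(U)\to G(\Ql)$ a $G$-local system. It is \emph{motivic} if the local system $\sigma_V$ is motivic for every $V\in\on{Rep}(G)$. It is \emph{irreducible} if its image lies in no proper parabolic subgroup, and \emph{rigid} if $H^1(X,j_*\fg^{\on{der}}_\sigma)=0$. Its local monodromy is \emph{quasi-unipotent} if an open subgroup of each inertia group acts unipotently. This last condition puts no restriction on wild ramification.

\begin{thm}\label{t:main}
Let $U$ be a smooth curve over any algebraically closed field. Every irreducible rigid $G$-local system on $U$ with quasi-unipotent local monodromy and finite order abelianization is motivic.
\end{thm}

This contains the main theorem of \cite{Fae}. Indeed, a complex representation of the topological fundamental group is defined over a finitely generated ring, so it is $\ell$-adically continuous for a suitable $\ell$ and a suitable isomorphism $\bC\simeq\Ql$. Moreover, an irreducible local system is isolated in its moduli space exactly when it is rigid in the above sense \cite[\S2.6]{Fae}.

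\subsubsection{} We prove a more general statement in which no ambient group appears. The \emph{monodromy group} of a local system is the Zariski closure of its monodromy. The Lie algebra of this group is itself a local system, through the adjoint action.

\begin{thm}\label{t:general}
Let $E$ be a semisimple local system on $U$ with quasi-unipotent local monodromy, and let $\fh$ be the Lie algebra of its monodromy group. If $H^1(X,j_*\fh)=0$, then $E$ is motivic.
\end{thm}

\subsection{The trace formula}

\subsubsection{} In place of the categorical spectral decomposition of \cite{Fae}, we use automorphic forms for general linear groups. Consider a family of curves over a base of finite type over $\bZ$, and local systems of bounded rank and ramification on its closed fibers. We impose finitely many conditions of two kinds:
\begin{itemize}
\item a given tensor construction has at least a given number of invariants;
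\item a given tensor construction has no subsystem of a given rank.
\end{itemize}
Suppose that on each closed fiber the solutions are irreducible and finite in number. Theorem \ref{t:realize} produces a single complex of geometric origin on the family whose fibers contain every solution with exactly the prescribed numbers of invariants. Since the complex does not depend on the fiber, one may then pass to the generic point of the base.

\subsection{Finiteness}

\subsubsection{} Tame rigid local systems with given local monodromy are isolated points of a character variety, so there are finitely many of them. In the wild case there is no character variety. We prove the following substitute.

\begin{thm}\label{t:finite}
Let $G$ be simple and let $U'\to U$ be a connected Galois cover. Up to isomorphism, there are only finitely many rigid $G$-local systems on $U$ with Zariski dense monodromy whose pullback to $U'$ has unipotent local monodromy.
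\end{thm}

\subsection{Overview of the proof of the main theorem}

\subsubsection{} Suppose that $G$ is simple and that $\sigma$ has Zariski dense monodromy. We first treat $A=\fg_\sigma$, viewed as a $GL_n$-local system. It is irreducible, it carries an invariant quadratic form and an invariant $3$-form, and it has no invariant $4$-form. Any local system with these properties is a local system of semisimple Lie algebras. If in addition its conductor is at most that of $A$, then it is rigid. So, with the ramification fixed as in Theorem \ref{t:finite}, conditions of the two kinds above determine $A$ up to finitely many possibilities.

\subsubsection{} Spread the curve out, and work on a fiber over a finite field. We construct a Hecke operator $w$ whose eigenvalue $w(E)$ vanishes unless the Langlands parameter $E$ satisfies the conditions. Invariants are detected by poles of $L$-functions. Subsystems are detected by multiplicative relations among the zeros of twisted $L$-functions. The operator $w$ kills all Eisenstein series, so the weighted sum
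\[
x\mapsto\sum_E c_E\,|w(E)|^2\,\tr(F_x,E)
\]
over cusp forms, with suitable constants $c_E$, is a count of Hecke modifications of vector bundles. It is therefore a combination of trace functions of motivic sheaves. Only finitely many geometric isomorphism classes contribute, so $A$ occurs in one of these sheaves. A second application of the same argument passes from $\fg_\sigma$ to the other representations of $G$.

\subsection{Relation to other work}

\subsubsection{} The plan of isolating a rigid local system spectrally, by applying Hecke operators to something motivic, is taken from \cite{Fae}, which builds on Yun's rigid automorphic data \cite{Yun}. The proof in \cite{Fae} relies on a forthcoming factorizable Satake functor and on a compatibility stated as a conjecture; see \S1.3 and \S4.2 there. We use neither.

For $k=\overline{\bF}_p$, Theorem \ref{t:main} follows from Lafforgue's work on shtukas \cite{Laf} once the local system is descended to a finite field. Tame local systems lift to characteristic zero, where \cite{Fae} applies. Neither route reaches wild ramification over a field transcendental over $\bF_p$. That case concerns higher-dimensional varieties over $\overline{\bF}_p$, where geometric origin is the subject of a question of Drinfeld \cite[Question 1.4]{Dri12}; see Corollary \ref{c:family}.

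\subsubsection{} Several of our tools have well-known sources. Counting local systems by the trace formula goes back to Drinfeld \cite{Dri81}. Weighting the trace formula by poles of $L$-functions is Langlands' proposal \cite{Lan}. Killing Eisenstein series with a Hecke operator is an idea of Lindenstrauss--Venkatesh \cite{LV}. The moment computation in \S\ref{ss:open} follows Katz \cite{Kat05}. Companions were applied to rigid local systems by Esnault--Groechenig \cite{EG18,EG20} and Klevdal--Patrikis \cite{KP}.

\subsubsection{} We do not prove Simpson's conjecture in higher dimension. As in \cite{Fae}, the smooth projective families that we obtain exist only over a dense open subset of $U$.

\subsection{Structure of the paper}

Section 2 collects preliminaries. Section 3 develops the weighted trace formula. Section 4 proves finiteness over $\overline{\bF}_p$. Section 5 proves the three theorems above.

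\subsection{Conventions}

We fix an isomorphism $\Ql\simeq\bC$. For a finite field $\bF$, its extension of degree $N$ is $\bF_N$. The geometric Frobenius at a point $x$ is $F_x$. Over a finite field, cohomology groups and subsystems are taken after extension to $\overline{\bF}$ unless we say otherwise. We write $h^0=\dim H^0$ and $\wedge^{-j}E=\wedge^jE^\vee$. A \emph{generic constituent} of a complex on a curve is an irreducible subquotient of the generic stalk of one of its cohomology sheaves.

\section{Basic notation}

\subsection{Preliminaries}

\subsubsection{Parabolic cohomology} Put
\[
\Hpar(U,W)=H^1(X,j_*W)=\ker\Big(H^1(U,W)\to\bigoplus_{x\in S}H^1(I_x,W)\Big).
\]
This group is unchanged on shrinking $U$, and it is compatible with direct image along finite \'etale covers. The kernel is unchanged if each inertia group $I_x$ is replaced by an open subgroup.

\subsubsection{Motivic local systems} For $f$ smooth and projective, $R^if_*\Ql$ is semisimple \cite[3.4.13]{Del} and is a shifted direct summand of $Rf_*\Ql$. Motivic local systems are stable under sums, summands, tensor products and duals. They are also stable under inverse and direct image along finite \'etale covers, so motivicity may be checked on such a cover.

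\begin{lem}\label{l:motivic}
Let $f:Y\to U$ be separated and of finite type. Every generic constituent of $Rf_!\Ql$ is motivic.
\end{lem}

\begin{proof}
Let $L$ be the perfect closure of $k(U)$. By \cite[Thm.~4.1]{dJ}, any reduced $L$-scheme of finite type has a dense open subset with a finite flat cover that is open in a smooth projective $L$-scheme. By excision and induction on dimension, each constituent of the Galois module $H^*_c(Y_{\overline L},\Ql)$ therefore occurs in the cohomology of a smooth projective $L$-scheme $Z$. A Frobenius twist of $Z$ is defined over $k(U)$ and has the same cohomology. Spread it out and use semisimplicity.
\end{proof}

\subsubsection{Finite fields}\label{s:weights} An irreducible local system on a curve over $\overline{\bF}_p$ is \emph{arithmetic} if its isomorphism class is fixed by a power of Frobenius. It then descends to a finite field with determinant of finite order \cite[\S1.3]{Del}, and this descent is pure of weight $0$ \cite[Th.~VII.6]{Laf}.

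We use two standard consequences of \cite{Del}. Let $W$ be a local system, pure of weight $0$, on a smooth geometrically connected variety $P$ over $\bF$.
\begin{itemize}
\item The upper limit, as $N\to\infty$, of the average of $|\tr(F_x,W)|^2$ over $P(\bF_N)$ is $h^0(\on{End}W)$.
\item Given finitely many such $W$ that are geometrically irreducible and pairwise geometrically non-isomorphic, their trace functions on $P(\bF_N)$ are asymptotically orthonormal. In particular they are linearly independent for large $N$.
\end{itemize}

\subsection{Specialization}\label{ss:spec}

\subsubsection{} Fix a prime $m\geq5$ invertible in $k$. Let $B$ be the spectrum of a finitely generated subring of $k$ containing $1/\ell m$ and the $m$-th roots of unity. To \emph{enlarge} $B$ means to enlarge this subring. All $B$-schemes are separated and of finite type.

A \emph{$B$-curve} $\cU$ is the complement of a nonempty union of disjoint sections in a smooth projective family of geometrically connected curves. We equip it with a section $s:B\to\cU$. Any finite diagram of smooth connected affine curves over $k$ comes from a diagram of $B$-curves for some $B$.

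\subsubsection{} Let $W$ be a local system on $U=\cU_k$. Choose a connected Galois cover $U''\to U$ on which $W$ has pro-$\ell$ monodromy, and enlarge $B$ so that it comes from a Galois cover of $B$-curves. Then $W$ is a representation of the quotient $\Pi$ of $\pi_1(U)$ which is an extension of $\on{Gal}(U''/U)$ by the maximal pro-$\ell$ quotient of $\pi_1(U'')$.

Let $\bar b$ be a geometric point over a closed point $b\in B$, and lift $\on{Spec}k\to B$ to the strict henselization at $\bar b$. By \cite[XIII, 2.9]{SGA} and Abhyankar's lemma, the groups $\Pi$ formed over $k$, over $\bar b$ and over the strict henselization are identified, together with their inertia subgroups. This defines a local system $W_{\bar b}$ on $\cU_{\bar b}$. It has the same monodromy group and local monodromy groups as $W$. It also has the same $\Hpar$, because $H^1(U,W)=H^1(\Pi,W)$.

\begin{lem}\label{l:spec}
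Let $\cK$ be a constructible complex on $\cU$. After enlarging $B$, the following holds. If $W$ is irreducible and $W_{\bar b}$ is a generic constituent of $\cK_{\bar b}$ for one closed point $b$, then $W$ is a generic constituent of $\cK_k$.
\end{lem}

\begin{proof}
Shrink $\cU$ so that the cohomology sheaves of $\cK$ are lisse, and choose $U''$ so that they too have pro-$\ell$ monodromy on it. After enlarging $B$, their restrictions to $U$ and to $\cU_{\bar b}$ are the same representations of $\Pi$.
\end{proof}

\subsection{Rigid local systems}

\subsubsection{}\label{s:R} Let $\nu:U'\to U$ be a connected Galois cover of affine curves, with group $\Gamma$. Let $\cR(\nu,n)$ be the set of isomorphism classes of local systems $A$ of rank $n$ on $U$ such that:
\begin{itemize}
\item[(R1)] $\nu^*A$ is irreducible and has unipotent local monodromy;
\item[(R2)] $h^0(U,\on{Sym}^2A)\geq1$ and $h^0(U,\wedge^3A)\geq1$;
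\item[(R3)] $h^0(U',\wedge^3A)\leq1$ and $h^0(U',\wedge^4A)=0$;
\item[(R4)] $\Hpar(U,A)=0$.
\end{itemize}

\begin{lem}\label{l:lie}
The two tensors in \textup{(R2)} make $A$ a local system of semisimple Lie algebras.
\end{lem}

\begin{proof}
By irreducibility the quadratic tensor is nondegenerate. It turns the second tensor into a nonzero bracket $\wedge^2A\to A$. Pairing the Jacobi expression with a fourth vector gives an invariant alternating $4$-form, which vanishes by (R3). The radical and the derived algebra are subsystems. The derived algebra is nonzero, hence equal to $A$. So the radical is a proper subsystem, hence zero.
\end{proof}

\section{Spectral decomposition}

\subsection{Geometric functions}

\subsubsection{} Let $T$ be a $B$-scheme. We call $\cK\in D^b_c(T,\Ql)$ \emph{geometric} if $\cK_k$ is a direct summand of a finite sum of complexes $Rf_!\Ql[i]$, with $f:Y\to T_k$ separated and of finite type. This class is stable under pullback, $!$-pushforward, tensor products and direct summands.

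A \emph{geometric function} on $T$ is a function of a finite field $\bF$ and a point $t\in T(\bF)$ which is a finite sum
\[
\sum_i c_i(|\bF|)\tr(F_t,\cK_i),
\]
where the $\cK_i$ are geometric and the $c_i$ are arbitrary. Geometric functions form a ring stable under pullback. By the Grothendieck--Lefschetz formula they are also stable under summation along the fibers of a morphism.

\subsubsection{} For a smooth curve $C\to T$, let $C^{[e]}$ be the scheme of relative \'etale divisors of degree $e$.

\begin{lem}\label{l:closedpoints}
Let $M$ be a geometric sheaf on $C$, and let $a\geq1$. Consider the function on $C^{[e]}$ equal to $\tr(F_x^a,M)$ on a divisor consisting of one closed point $x$, and to $0$ on all other divisors. This function is geometric.
\end{lem}

\begin{proof}
By Newton's formula, $\tr(F_x^a,M)$ is a linear combination of traces of $F_x$ on direct summands of $M^{\otimes a}$. So we may take $a=1$. Push $M^{\boxtimes e}$ forward from the scheme of ordered $e$-tuples of distinct points. The cyclic permutation $\theta$ acts on the resulting sheaf, and the trace of $\theta F$ is $e$ times the function in question. This trace is a linear combination of the trace functions of the eigensheaves of $\theta$, which are geometric.
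\end{proof}

\subsection{Automorphic forms}

\subsubsection{} Let $\cU=\cX-S$ be a $B$-curve of genus $g$, and let $r\geq2$. We consider vector bundles of rank $r$ on $\cX$ with one of two kinds of level structure:
\begin{itemize}
\item \emph{Iwahori level}: a full flag at each point of $S$;
\item \emph{level $\fn$}, for an effective divisor $\fn$ supported on $S$: a surjection onto $\cO_\fn$.
\end{itemize}
Let $\on{Bun}$ be their moduli stack. For $b\in B(\bF)$, let $L^2_b$ be the space of square-integrable functions on the groupoid $\on{Bun}_b(\bF)$ modulo twisting by $\cO(s)$. The bundles of degree in $[0,r)$ represent this quotient.

For a reduced effective divisor $D\subset\cU_b$ and $0\leq j\leq r$, let $\mathsf T^j_D$ be the operator of summation over lower modifications whose quotient is free of rank $j$ over $\cO_D$. Let $\mathsf T_D^{-j}$ be the analogous sum over upper modifications. A Weil sheaf $E$, lisse of rank $r$ on $\cU_b$, defines a character of the algebra generated by these operators:
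\[
\mathsf T^j_x\mapsto q_x^{|j|(r-|j|)/2}\tr(F_x,\wedge^jE),\qquad q_x=|\bF|^{\deg x}.
\]

\subsubsection{} We need the following known facts.

\begin{thm}\label{t:langlands}
\textup{(a)} The cusp forms in $L^2_b$ form a finite-dimensional space. The characters occurring in it are exactly those of the irreducible local systems $E$ with $\det(F_s,E)=1$ that have unipotent local monodromy \textup{(}for Iwahori level\textup{)} or Artin conductor at most $\fn$ \textup{(}for level $\fn$\textup{)}. These $E$ are pure of weight $0$.

\textup{(b)} The orthogonal complement is a direct integral of characters of reducible semisimple Weil sheaves. These have unipotent local monodromy, respectively conductor at most $r\fn$.

\textup{(c)} There is an open substack $\Omega\subset\on{Bun}$ of finite type over $B$, consisting of bundles of degree in $[0,r)$, which supports all cusp forms for all $b$.
\end{thm}

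\begin{proof}
Part (a) is the Langlands correspondence with its local compatibility \cite[Th.~VI.9, Cor.~VII.5]{Laf}, combined with the descriptions of Iwahori-fixed vectors \cite{Bor} and of newforms \cite{JPSS}.

By \cite{MW}, the complement is a direct integral of subquotients of representations induced from cuspidal representations of proper Levi subgroups. If such an induced representation has a vector fixed by an Iwahori subgroup, or by the principal congruence subgroup of level $\fn$, then so does each inducing representation. In the second case the conductor of a factor of rank $r'$ is at most $r'\fn$. To see this, apply the local functional equation of \cite{GJ} to the characteristic function of the congruence subgroup. This gives (b).

Part (c) is Harder's argument \cite{Har}. Put $\fn=S$ in the Iwahori case. Suppose that two consecutive Harder--Narasimhan slopes of a bundle $\cE$ differ by more than $2g-2+\deg\fn$, and let $\cE'\subset\cE$ be the corresponding subbundle. Then $H^1(\mathcal Hom(\cE/\cE',\cE')(-\fn))=0$. So any function in $L^2_b$ agrees at $\cE$ with one of its constant terms, and cusp forms vanish there.
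\end{proof}

\subsection{Hecke functions}

\subsubsection{} Fix finitely many $B$-curves $\cU_i$, each with a rank $r_i$ and a level. A \emph{parameter} at $b$ is a tuple $E=(E_i)$ of sheaves occurring in Theorem \ref{t:langlands}(a) or (b). It is \emph{cuspidal} if all $E_i$ occur in (a). In that case $d(E)\geq1$ denotes the product of the dimensions of the corresponding spaces of cusp forms.

A \emph{Hecke function} $h$ on a $B$-scheme $T$ assigns to each $t\in T(\bF)$ an element of the tensor product of the Hecke algebras. It is required to be a finite sum of expressions
\begin{equation}\label{eq:hecke}
\sum_{z\in Z(\bF),\ z\mapsto t}\phi(z)\,\mathsf T^{j_1}_{D_1(z)}\cdots\mathsf T^{j_a}_{D_a(z)}.
\end{equation}
Here $Z\to T$ is a map of $B$-schemes, $\phi$ is a geometric function on $Z$, and each $D_\alpha$ is a map from $Z$ to some $\cU_i^{[e]}$. We write $h(t,E)$ for the eigenvalue at $E$. Hecke functions form a ring, stable under pullback and summation along fibers.

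\begin{prop}\label{p:trace}
Suppose that $h(t,E)=0$ whenever $E$ is not cuspidal. Then
\[
t\mapsto\sum_{E\ \mathrm{cuspidal}}d(E)\,h(t,E)
\]
is a geometric function on $T$.
\end{prop}

\begin{proof}
The operator $h(t)$ kills the orthogonal complement of the cusp forms in the tensor product of the spaces $L^2_b$. So the displayed sum is its trace, and its kernel is supported on $\Omega\times\Omega$, where $\Omega$ now denotes the product of the stacks in Theorem \ref{t:langlands}(c). The trace is the sum of the diagonal values of the kernel over the groupoid $\Omega_b(\bF)$.

Write $\Omega=Y/H$ with $Y$ a $B$-scheme and $H$ a product of general linear groups. The groupoid sum is then $|H(\bF)|^{-1}$ times a sum over $Y_b(\bF)$. For a product of operators as in \eqref{eq:hecke}, the diagonal value at $y$ counts chains of modifications starting at $y$, together with an isomorphism of the last term with the twist of $y$ of the same degree. The triples consisting of $z$, $y$ and such a chain form a $B$-scheme. We are summing $\phi$ along the fibers of its map to $T$.
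\end{proof}

\subsubsection{}\label{s:expression} Let $\cC$ be a $B$-curve with finite \'etale maps $\nu_i$ to some of the $\cU_i$. Let $M$ be a geometric sheaf on $\cC\times_BT$, and let $\rho_i$ be algebraic representations of $GL_{r_i}$. Put
\[
W(E)=M_t\otimes\bigotimes_i\nu_i^*\rho_i(E_i).
\]

\begin{lem}\label{l:L}
Each coefficient of the power series $L(\cC_b,W(E),z)$ is of the form $h(t,E)$ for a Hecke function $h$ on $T$.
\end{lem}

\begin{proof}
Each coefficient is a universal polynomial in sums $\sum_x\tr(F_x^a,W(E))$, where $x$ runs over the closed points of a given degree $e$ whose images $x_i=\nu_i(x)$ have given degrees $e_i$. The factor $\tr(F_{x_i}^{ae/e_i},\rho_i(E_i))$ is a polynomial in the traces $\tr(F_{x_i},\wedge^jE_i)$, with $|j|\leq r_i$. So the sum is a combination of expressions \eqref{eq:hecke}. For $Z$ take the incidence scheme in $T\times_B\cC^{[e]}\times_B\prod_i\cU_i^{[e_i]}$. For $\phi$ take the product of the functions given by Lemma \ref{l:closedpoints} for $M$ on $\cC\times_BT$ and for the constant sheaves on the $\cU_i$.
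\end{proof}

\subsection{Closed conditions}\label{ss:closed}

\subsubsection{} Take $T=B$ in \S\ref{s:expression}. Assume that $M$ is lisse, pure of integer weight and tame on each fiber, and that $M^\vee$ is also geometric. For $a\geq1$, we call the inequality $h^0(W(E))\geq a$ a \emph{closed condition}.

\begin{lem}\label{l:closed}
There is a Hecke function $\Delta$ on $B$ such that $\Delta(b,E)=0$ if $h^0(W(E))<a$, and $\Delta(b,E)\neq0$ if $E$ is cuspidal and $h^0(W(E))=a$.
\end{lem}

\begin{proof}
Write $L(\cC_b,W(E),z)=\sum c_iz^i=P_1(z)/P_2(z)$, where $P_i=\det(1-zF,H^i_c)$. Since $W(E)$ is geometrically semisimple, $\deg P_2=h^0(W(E))$. By Theorem \ref{t:langlands} and the Grothendieck--Ogg--Shafarevich formula, there is an integer $d_0>\deg P_1$ independent of $b$ and $E$. Put
\[
\Delta=\det(c_{d_0+i+j})_{0\leq i,j<a}.
\]
The sequence $(c_i)_{i\geq d_0}$ satisfies the linear recurrence given by $P_2$. So $\Delta=0$ if $\deg P_2<a$.

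Suppose that $E$ is cuspidal and $\deg P_2=a$. Then $W(E)$ is pure, so $P_1$ and $P_2$ are coprime for reasons of weight. A relation among the columns of the matrix would propagate, by the recurrence, to a recurrence of order less than $a$. This contradicts coprimality.
\end{proof}

\subsection{Open conditions}\label{ss:open}

\subsubsection{} Let $\cU=\cX-S$ be one of the curves $\cU_i$ with Iwahori level. Let $W=\rho(E_i)$ for a representation $\rho$ of dimension $r$. Then $W$ has unipotent local monodromy. For $r'\geq1$, we call the requirement that $W$ have no subsystem of rank $r'$ an \emph{open condition}. We detect it with Kummer twists.

Choose $\infty\in S$ and a multiple $d$ of $m$ with $d>2g+8+r|S|$. Let $P$ be the scheme of sections $f$ of $\cO(d\infty)$ having $d$ distinct zeros, all in $\cU$. It is fiberwise dense and open in a vector bundle over $B$. Fix a character $\chi$ of $\mu_m$ of order $m$. Let $\tau_f$ be the corresponding summand for the cover $y^m=f$, extended by zero at the zeros of $f$. It is unramified along $S$. The $\tau_f$ form a geometric sheaf on $\cU\times_BP$.

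\subsubsection{} The compactly supported cohomology of $W\otimes\tau_f$ is concentrated in degree one. We denote it by $N_f(W)$. Its dimension is $re$, where $e=2g-2+|S|+d$. For a subset $I\subset\{1,\dots,re\}$, let $\gamma_I(f)$ be the product of the corresponding eigenvalues of Frobenius on $N_f(W)$. Put $\delta_f=\det(F,N_f(\Ql))$ and $\mu=m\cdot r!$, and define
\[
\Theta(f,f',W)=\prod_{|I|=|J|=r'e}\Big(\gamma_I(f)^\mu\,\delta_{f'}^{\mu r'}-\gamma_J(f')^\mu\,\delta_f^{\mu r'}\Big).
\]
This is an integer polynomial in coefficients of $L$-functions. By Lemma \ref{l:L}, it comes from a Hecke function on $P\times_BP$.

\begin{prop}\label{p:open}
\textup{(a)} If $W$ has a subsystem of rank $r'$, then $\Theta(f,f',W)=0$ for all $f,f'$.

\textup{(b)} Suppose that $E_i$ is cuspidal and that $W$ has no subsystem of rank $r'$. Then for all sufficiently divisible $N$ there are $f,f'\in P_b(\bF_N)$ with $\Theta(f,f',W_{\bF_N})\neq0$.
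\end{prop}

\begin{proof}
\emph{Step 1.} We prove (a). Over $\bF_{r!}$, Frobenius preserves each geometric isotypic component of $W$. So over this field there is a Weil subsheaf $W'\subset W$ of rank $r'$.

At each point of $\cX_b$, one of $W'$ and $\tau_f$ is unramified. The product formula for $\varepsilon$-factors and the formula for unramified twists \cite[3.2.1.1, 3.1.5.6]{Lau} therefore give, over $\bF_{r!}$,
\[
\frac{\det(F,N_f(W'))}{\det(F,N_f(\Ql))^{r'}}=c\cdot\zeta_f\cdot\prod_{f(x)=0}\det(F_x,W'),
\]
where $c$ is independent of $f$ and $\zeta_f^m=1$. The sheaf $\det W'$ is unramified on $\cX_b$, and the zero divisors of the various $f$ are linearly equivalent. By class field theory the last product is independent of $f$. Take for $I$ and $J$ the eigenvalues belonging to $W'$. The corresponding factor of $\Theta$ vanishes.

\emph{Step 2.} We turn to (b). After extending $\bF$, the semisimplification of $W$ is a sum of constant twists of geometrically irreducible local systems $W_\alpha$ of weight $0$, pairwise geometrically non-isomorphic. Let $r_\alpha$ be the rank of $W_\alpha$ and $a_\alpha$ its multiplicity. There is an exact sequence
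\begin{equation}\label{eq:boundary}
0\to\bigoplus_{x\in S}W_\alpha^{I_x}\otimes\tau_{f,x}\to N_f(W_\alpha)\to N_{\alpha,f}\to0,
\end{equation}
where $N_{\alpha,f}$ is parabolic cohomology. On a dense open subset $P^\circ\subset P_b$, the $N_{\alpha,f}$ form a local system $N_\alpha$ which is pure of weight $1$. Its rank $n_\alpha$ satisfies
\begin{equation}\label{eq:ranks}
5\leq r_\alpha(e-|S|)\leq n_\alpha\leq r_\alpha e.
\end{equation}
We claim that the geometric monodromy group of $\bigoplus_\alpha N_\alpha$ contains $\prod_\alpha SL_{n_\alpha}$.

Over an extension with $q$ elements, view $\chi$ as a multiplicative character with $\chi(0)=0$, and put
\[
S_\alpha(f)=-q^{-1/2}\sum_{x\in\cU_b(\bF_q)}\tr(F_x,W_\alpha)\chi(f(x)).
\]
On $P^\circ$ this is $q^{-1/2}\tr(F_f,N_\alpha)+O(q^{-1/2})$. Average over all sections $f$ of $\cO(d\infty)$. The values of $f$ at any eight distinct points are independent and uniformly distributed. Since $m\geq5$, for $a\leq4$ the average of $\prod_{i\leq a}\chi(f(x_i))\overline{\chi(f(y_i))}$ is zero unless the $y_i$ are a permutation of the $x_i$. In that case it is $1+O(1/q)$. By \S\ref{s:weights},
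\[
\on{Avg}|S_\alpha|^8\to24,\qquad\on{Avg}|S_\alpha S_\beta|^2\to1\quad(\alpha\neq\beta).
\]
These limits bound the corresponding averages over $P^\circ$. Hence $h^0(\on{End}N_\alpha^{\otimes4})\leq24$, and for $\alpha\neq\beta$ both $N_\alpha\otimes N_\beta$ and $N_\alpha\otimes N_\beta^\vee$ are geometrically irreducible.

A reductive subgroup of $GL(V)$, with $\dim V\geq5$, whose commutant on $V^{\otimes4}$ has dimension $24$ contains $SL(V)$ \cite[Thm.~1.4]{GT}. So the group of $N_\alpha$ contains $SL_{n_\alpha}$. Moreover, $N_\alpha$ is not a rank one twist of $N_\beta$ or $N_\beta^\vee$. The claim now follows from the Goursat--Kolchin--Ribet criterion \cite[1.8.2]{Kat90}.

\emph{Step 3.} Regard $\Theta$ as a class function on the monodromy group over $P^\circ\times P^\circ$. It depends only on semisimplifications. After semisimplifying, the derived group $\prod SL_{n_\alpha}$ acts trivially on $\delta$ and on the first term of \eqref{eq:boundary}. For $u$ in a maximal torus of this group, the value of $\Theta$ at $(u,1)$ is a power of $\prod_I(\gamma_I(u)^\mu-1)$.

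Suppose that one of the characters $\gamma_I$ of the torus is trivial. Then for each $\alpha$, the set $I$ contains every weight of $N_\alpha$ the same number $c_\alpha\leq a_\alpha$ of times. It has at most $r|S|$ further elements. By \eqref{eq:ranks},
\[
\Big|r'e-\sum c_\alpha r_\alpha e\Big|\leq r|S|<e.
\]
So $r'=\sum c_\alpha r_\alpha$ is the rank of a subsystem of $W$, contrary to assumption.

Thus $\Theta$ is nonzero at some element of the geometric fundamental group of $P^\circ\times P^\circ$. By continuity it is nonzero on a neighborhood of that element in the arithmetic fundamental group. Part (b) follows from the Chebotarev density theorem.
\end{proof}

\subsection{The realization theorem}

\subsubsection{} Fix finitely many closed and open conditions. A \emph{solution} at $b$ is a parameter satisfying all of them. A solution is \emph{exact} if equality holds in each closed condition.

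\begin{thm}\label{t:realize}
Assume the following for every finite field $\bF$ and every $b\in B(\bF)$.
\begin{itemize}
\item All components of all solutions at $b$ are geometrically irreducible.
\item The first components of the solutions at $b$, over all extensions $\bF_N$, fall into finitely many geometric isomorphism classes.
\end{itemize}
Then there is a geometric complex $\cK$ on $\cU_1$ such that, for every $b$ and every exact solution $E$ at $b$, the local system $E_{1,\bar b}$ is a generic constituent of $\cK_{\bar b}$.
\end{thm}

\begin{proof}
Let $w$ be the product of the functions $\Delta$ and $\Theta$ attached to the conditions. It is a Hecke function on the product $T$ of the schemes $P\times_BP$, one for each open condition. It vanishes unless $E$ is a solution, and solutions are cuspidal.

The function $w$ is an integer polynomial in coefficients of $L$-functions. Replace each sheaf in these $L$-functions by its dual, Tate twisted so as to keep the weight. This gives a Hecke function $\bar w$ which is the complex conjugate of $w$ at cuspidal parameters. By Proposition \ref{p:trace},
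\[
\Phi(x)=\sum_Ed(E)\sum_{t\in T_b(\bF)}|w(t,E)|^2\,\tr(F_s,E_1^\vee)\tr(F_x,E_1)
\]
is a geometric function on $\cU_1$. Let $\cK$ be the direct sum of the complexes in an expression for $\Phi$.

Fix $b$ and an exact solution $E$. Choose a dense open $V\subset\cU_{1,b}$ on which $\cK_b$ has lisse cohomology. List the geometric isomorphism classes of the first components of solutions together with the generic constituents of $\cK_{\bar b}$. After extending $\bF$, they are represented by local systems $L_1=E_1,L_2,\dots,L_a$ of weight $0$ on $V$. The product $\tr(F_s,L^\vee)\tr(F_x,L)$ is unchanged by a constant twist of $L$. So on $V(\bF_N)$,
\[
\Phi(x)=\sum_ic_i(N)\tr(F_s,L_i^\vee)\tr(F_x,L_i),
\]
where each $c_i(N)$ is a sum of nonnegative terms.

By Lemma \ref{l:closed} and Proposition \ref{p:open}, $c_1(N)>0$ for all multiples $N$ of some integer. The trace $\tr(F_s,L_1^\vee)$ is a sum of $N$-th powers of nonzero numbers, so it is nonzero for infinitely many of these $N$. On the other hand, $\Phi$ is a linear combination of the trace functions of those $L_i$ that are generic constituents of $\cK_{\bar b}$. By the linear independence in \S\ref{s:weights}, $L_1$ is one of them.
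\end{proof}

\section{Finiteness of rigid local systems}

In this section $k=\overline{\bF}_p$. We keep the notation of \S\ref{s:R}, write $U'=X'-S'$, and show that $\cR(\nu,n)$ is finite.

\subsection{Descent to a finite field}

\subsubsection{} The first step is a form of Weil's rigidity argument \cite{Wei}.

\begin{lem}\label{l:arithmetic}
Every $A\in\cR(\nu,n)$ is arithmetic.
\end{lem}

\begin{proof}
Let $\Pi$ be the quotient of $\pi_1(U)$ which is an extension of $\Gamma$ by the tame fundamental group of $U'$. It has finitely many topological generators $g_1,\dots,g_a$. By Lemma \ref{l:lie}, $A$ is given by a homomorphism $\sigma:\Pi\to H(L)$. Here $L/\mathbb Q_\ell$ is finite, and $H$ is the automorphism group of a semisimple Lie algebra, which is also $\on{Lie}H$.

A suitable power of Frobenius gives an automorphism $\varphi$ of $\Pi$. It sends a generator $t$ of each inertia group of $U'$ to a conjugate of $t^q$, for a power $q$ of $p$. Put $\sigma_i=\sigma\circ\varphi^{i!}$. Since $\on{Aut}\Pi$ is profinite, $\sigma_i\to\sigma$. Since $\sigma(t)$ is unipotent, $\sigma_i(t)$ lies in its geometric conjugacy class. Suppose that no $\sigma_i$ is conjugate to $\sigma$.

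Choose an analytic submanifold $\Sigma\subset H(L)^a$ through $(\sigma(g_\alpha))_\alpha$ whose tangent space is complementary to that of the conjugacy orbit. Conjugating the $\sigma_i$ by elements tending to $1$, we may assume that $(\sigma_i(g_\alpha))_\alpha\in\Sigma$. Fix a $\sigma$-stable lattice. For large $i$, let $\epsilon_i\neq0$ generate the smallest ideal modulo which $\sigma_i$ and $\sigma$ agree. Then $\epsilon_i\to0$, and
\[
c_i=\epsilon_i^{-1}(\sigma_i\sigma^{-1}-1)
\]
is integral and is a cocycle modulo $\epsilon_i$. Pass to a subsequence converging on the $g_\alpha$. Cocycles are determined by their values on generators, so the convergence is uniform.

The limit is a continuous cocycle $c:\Pi\to\on{Lie}H$. The vector $(c(g_\alpha))_\alpha$ is nonzero and tangent to $\Sigma$, so $c$ is not a coboundary. Each $c(t)$ is tangent to the conjugacy class of $\sigma(t)$, so $c$ is a coboundary on the inertia groups of $U'$. This contradicts (R4).
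\end{proof}

\subsection{Crystalline companions}

\subsubsection{}\label{s:companion} Let $\cO$ be the ring of Witt vectors of $k$ and $K=\cO[1/p]$. Choose a smooth lift $(\cX',\mathcal S')$ of $(X',S')$ over $\cO$. We do not lift the action of $\Gamma$. Fix an isomorphism $\Ql\simeq\overline{\mathbb Q}_p\subset\overline K$.

Let $A\in\cR(\nu,n)$, descended to a finite field with determinant of finite order. By \cite[Thm.~4.4.1]{Abe}, there is an overconvergent $F$-isocrystal $A^\dagger$ with the same Frobenius polynomials. We recall three standard facts.
\begin{itemize}
\item On an affine curve, an object of weight $0$, whether $\ell$-adic or $p$-adic, is geometrically semisimple. Its $h^0$ is the number of poles of its $L$-function, and $\dim\Hpar$ is the number of zeros of absolute value $q^{-1/2}$ (\cite{Del}, \cite[\S10]{Cre}, \cite[\S3]{DAd}).
\item Companions have unipotent local monodromy simultaneously \cite[\S2.4]{Ked22}.
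\item Overconvergent isocrystals with unipotent local monodromy are equivalent to convergent logarithmic isocrystals with nilpotent residues \cite[Thm.~6.4.5]{Ked07}.
\end{itemize}

By the first two facts, $A^\dagger$ satisfies (R1)--(R4). By the third and GAGA, $\nu^*A^\dagger$ is a vector bundle $\cE_A$ on $\cX'_{\overline K}$ with an irreducible logarithmic connection with nilpotent residues. Its parabolic cohomology is
\begin{equation}\label{eq:par}
\ker\Big(H^1_{\on{dR}}(\cX'_{\overline K},\log\mathcal S';\cE_A)\to\bigoplus_{x\in S'}\on{coker}(\on{res}_x)\Big);
\end{equation}
see \cite[\S9]{Cre}. The group $\Gamma$ acts on it through pullback of isocrystals, and the invariants vanish by (R4).

If $\cE_A\simeq\cE_{A'}$, the first fact gives $\nu^*A\simeq\nu^*A'$, so $A$ and $A'$ differ by a character of $\Gamma$. It therefore suffices to show that the $\cE_A$ fall into finitely many isomorphism classes.

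\subsubsection{} We put all the $\cE_A$ in one noetherian family on which pullback by $\Gamma$ makes sense.

\begin{lem}\label{l:family}
There are a noetherian $\cO$-algebra $R$ and a vector bundle $\cE$ with logarithmic connection on $\cX'_R$ with the following properties.
\begin{itemize}
\item Each $\cE_A$ is a fiber of $\cE$ at a point of $\on{Spec}R[1/p]$ with residue field finite over $K$.
\item For each $\gamma\in\Gamma$ there is a logarithmic connection $\gamma^*\cE$ on $\cX'_R$ which induces the pullback of isocrystals at these points and on their infinitesimal neighborhoods.
\end{itemize}
\end{lem}

\begin{proof}
Let $\cE_A$ be defined over a finite extension $K'/K$. Let $\partial$ be the derivation attached to a local coordinate at the generic point of the special fiber. By convergence, $\partial^i$ tends to zero as an operator on $\cE_A$ there. So there is a $\partial$-stable lattice at that point, and every such lattice has reduction with nilpotent $p$-curvature. A stable lattice defines a reflexive, hence locally free, model of $\cE_A$ with logarithmic connection on the regular surface $\cX'_{\cO_{K'}}$.

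The generic fiber is semistable, because nilpotence of the residues forces all subconnections to have degree zero. By Langton's theorem for connections \cite[\S5]{Lgr}, the model can be chosen with semistable reduction. For a semistable logarithmic connection, consecutive Harder--Narasimhan slopes of the underlying bundle differ by at most $\deg\Omega^1_{X'}(S')$. So these bundles form a bounded family. Taking the scheme of connections over an open subset of a Quot scheme, and then a finite affine cover, we obtain an affine $\cO$-scheme $Q$ of finite type with a family containing all our models.

Let $R$ be the completion of $\cO(Q)$ along the closed subset of the special fiber where the $p$-curvature is nilpotent. Our points extend to $R$. The connection over $R$ is topologically quasi-nilpotent, so it is a logarithmic crystal \cite[Thm.~6.2]{Kato}. Explicitly, lift $\gamma$ locally to the formal completion of $(\cX',\mathcal S')$ and glue the local pullbacks by Taylor's formula. Formal GAGA gives $\gamma^*\cE$. The pullback of isocrystals is defined by the same formula. It applies on the infinitesimal neighborhoods, where $\cE$ is a successive extension of copies of its fiber.
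\end{proof}

\subsection{Proof of finiteness}

\subsubsection{} We now show that the family is constant along any subvariety in which the $\cE_A$ are dense.

\begin{prop}\label{p:finite}
For $k=\overline{\bF}_p$, the set $\cR(\nu,n)$ is finite.
\end{prop}

\begin{proof}
\emph{Step 1.} Call the points of Lemma \ref{l:family} \emph{marked}. Let $Z$ be an irreducible component of their Zariski closure in $\on{Spec}R[1/p]$, with its reduced structure. There are finitely many such $Z$. It suffices to show that the marked points of $Z$ give finitely many isomorphism classes.

De Rham cohomology on $\cX'_Z$ is computed by perfect complexes, and the marked points are dense. So over a dense open $Z^\circ\subset Z$, the modules of horizontal sections of $\on{Sym}^2\cE$, of $\wedge^3\cE$ and of $\mathcal Hom(\gamma^*\cE,\cE)$ are free of rank one and commute with base change. We may also assume that $\wedge^4\cE$ has no horizontal sections there. Shrinking $Z^\circ$, we arrange the following.
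\begin{itemize}
\item As in Lemma \ref{l:lie}, $\cE$ is a bundle of semisimple Lie algebras with connection.
\item Each generator $\phi_\gamma:\gamma^*\cE\to\cE$ is an isomorphism. It multiplies the bracket by a unit, so it has a unique rescaling that preserves the bracket. We use this rescaling.
\item At each point of $S'$, the residue stays in a single nilpotent orbit.
\end{itemize}
At a marked point the $\phi_\gamma$ give the descent datum of $\nu^*A^\dagger$, because the bracket is defined on $U$.

\emph{Step 2.} Let $z\in Z^\circ$ be marked, with maximal ideal $\fm$ and residue field $K'$. The completed local ring is a $K'$-algebra. We show by induction on $i$ that $\cE$ is constant modulo $\fm^i$ as a bundle of Lie algebras with connection.

Suppose this holds modulo $\fm^i$. All derivations of a semisimple Lie algebra are inner. So the difference between $\cE$ and the constant family modulo $\fm^{i+1}$ is a class
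\[
\kappa\in H^1_{\on{dR}}(\cX'_{K'},\log\mathcal S';\cE_z)\otimes\fm^i/\fm^{i+1}.
\]
The endomorphisms of the constant connection are scalars, and the only invertible scalar preserving the bracket is $1$. Hence each $\phi_\gamma$ is constant modulo $\fm^i$, and its existence modulo $\fm^{i+1}$ says that $\gamma$ fixes $\kappa$. The residue at $x$ moves within its orbit, so the image of $\kappa$ in $\on{coker}(\on{res}_x)\otimes\fm^i/\fm^{i+1}$ is zero. The components of $\kappa$ thus lie in the $\Gamma$-invariants of \eqref{eq:par}, and $\kappa=0$.

\emph{Step 3.} It follows that $\cE$ is constant over the completed local ring at $z$. The locus of points $y\in Z\otimes_KK'$ admitting a nonzero horizontal map $\cE_z\to\cE_y$ is closed. We have just seen that it dominates $Z$, so it surjects onto $Z$. By irreducibility, the fiber at every marked point of $Z$ is isomorphic to one of the finitely many Galois conjugates of $\cE_z$.
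\end{proof}

\section{Motivic realization of rigid local systems}

We return to an arbitrary algebraically closed field $k$. Removing a point, we may assume that $U$ is affine.

\subsection{The adjoint local system}

\subsubsection{} Let $\fh$ be a simple Lie algebra of dimension $n$, and let $\nu:U'\to U$ be a connected Galois cover.

\begin{prop}\label{p:adjoint}
Consider the local systems of Lie algebras $A$ on $U$ with fiber $\fh$ such that $\Hpar(U,A)=0$, the local monodromy of $\nu^*A$ is unipotent, and the monodromy group of $\nu^*A$ is the adjoint group of $\fh$. These local systems are motivic, and there are finitely many of them.
\end{prop}

\begin{proof}
\emph{Step 1.} Spread $\nu$ out to a cover of $B$-curves. Let $\fn$ be an effective divisor supported on $S$ of degree $n(2-2g)$. Consider parameters $(E_1,E_2)$ of rank $n$, with $E_1$ of level $\fn$ on $\cU$ and $E_2$ of Iwahori level on $\cU'$. Impose the closed conditions
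\[
h^0(\nu^*E_1^\vee\otimes E_2)\geq1,\qquad h^0(\on{Sym}^2E_1)\geq1,\qquad h^0(\wedge^3E_1)\geq1.
\]
Impose also the open conditions that $E_2$ have no subsystem of rank $1,\dots,n-1$, that $\wedge^3E_2$ have none of rank $2$, and that $\wedge^4E_2$ have none of rank $1$.

For a solution, $E_2$ is geometrically irreducible and geometrically isomorphic to $\nu^*E_1$. So $E_1$ is geometrically irreducible and satisfies (R1)--(R3). Being cuspidal, it has conductor at most $\fn$. The Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{eq:GOS}
\dim\Hpar(E_1)=\deg\on{cond}(E_1)-n(2-2g)\leq0,
\end{equation}
which is (R4). By Proposition \ref{p:finite}, Theorem \ref{t:realize} applies. Let $\cK$ be the sum of the resulting complexes over the finitely many choices of $\fn$. It does not depend on $A$.

\emph{Step 2.} Let $A$ be as in the statement. Enlarge $B$ as in \S\ref{ss:spec} and Lemma \ref{l:spec}, and choose a closed point $b$. The Killing form and the Cartan $3$-form are preserved by all automorphisms of $\fh$. Moreover,
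\[
\dim(\wedge^3\fh)^\fh=1,\qquad(\wedge^4\fh)^\fh=0,
\]
and nontrivial irreducible representations of the adjoint group have dimension at least $3$. So $A_{\bar b}$ satisfies (R1)--(R4). The pair $(A_{\bar b},\nu^*A_{\bar b})$ satisfies all the conditions of Step 1, with equality in the closed ones.

By Lemma \ref{l:arithmetic}, this pair descends to a finite field. Twist each component so that $\det F_s=1$. By the equality in \eqref{eq:GOS}, the conductor of $A_{\bar b}$ is one of the divisors $\fn$. Thus we have an exact solution, and $A_{\bar b}$ is a generic constituent of $\cK_{\bar b}$. By Lemma \ref{l:spec}, $A$ is one of the finitely many generic constituents of $\cK_k$. It is motivic by Lemma \ref{l:motivic}.
\end{proof}

\subsection{The other representations}

\subsubsection{} We now apply Theorem \ref{t:realize} again, with motivic sheaves as coefficients.

\begin{prop}\label{p:lift}
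Let $H$ be simple and simply connected. Let $\sigma:\pi_1(U)\to H(\Ql)$ have Zariski dense pro-$\ell$ image and unipotent local monodromy. If its adjoint local system is motivic, then $\sigma$ is motivic.
\end{prop}

\begin{proof}
Let $V$ be the local system attached to an irreducible representation of dimension $r\geq2$. Write $\on{End}V=\bigoplus L_\alpha^{\oplus a_\alpha}$ with the $L_\alpha$ irreducible and distinct. Each $L_\alpha$ is a summand of a tensor power of the adjoint local system, so it is motivic.

After shrinking $U$ and enlarging $B$, we find smooth projective morphisms $f_\alpha$ to $\cU$ and local systems $M_\alpha\subset R^{i_\alpha}f_{\alpha*}\Ql$ whose restrictions to $U$ are the nonzero $L_\alpha$-isotypic components, say $L_\alpha^{\oplus e_\alpha}$. By \S\ref{ss:spec}, we may assume that $M_{\alpha,\bar b}\simeq L_{\alpha,\bar b}^{\oplus e_\alpha}$ for all $b$. The $M_\alpha$ and their duals then satisfy the assumptions of \S\ref{ss:closed}. On parameters $E$ of rank $r$ and Iwahori level, impose the closed conditions
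\[
h^0(M_\alpha^\vee\otimes\on{End}E)\geq e_\alpha a_\alpha\quad\text{for all }\alpha,\qquad h^0(\det E)\geq1.
\]

Let $E$ be any semisimple local system of rank $r$ on $\cU_{\bar b}$ that has unipotent local monodromy and satisfies these conditions. Comparing ranks, $\on{End}E\simeq\on{End}V_{\bar b}$. Hence $E$ is irreducible, and its projective representation is the composite of $\sigma_{\bar b}$ with an algebraic homomorphism $H\to PGL_r$. The latter lifts to $\rho:H\to SL_r$. So $E\simeq\rho(\sigma_{\bar b})\otimes\psi$, where $\psi$ is an everywhere unramified character with $\psi^r=1$. There are finitely many possibilities for $\rho$ and $\psi$. Thus Theorem \ref{t:realize} applies.

The finite set just described is stable under Frobenius and contains $V_{\bar b}$. So $V_{\bar b}$ is arithmetic, and a suitable descent of it is an exact solution. Lemmas \ref{l:spec} and \ref{l:motivic} show that $V$ is motivic.
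\end{proof}

\subsection{Putting it together}

\subsubsection{} It remains to reduce to simple groups.

\begin{proof}[Proof of Theorem \ref{t:general}]
Let $H$ be the monodromy group of $E$. It is reductive. We first check that $\fh$ is semisimple. Let $\mathfrak z$ be the Lie algebra of the torus $H^\circ/[H^\circ,H^\circ]$; it is a direct summand of the local system $\fh$. On the cover of $U$ with group $\pi_0(H)$, the logarithm of the monodromy in this torus is a Galois invariant class in $H^1$. It vanishes on inertia by quasi-unipotence, so it lies in $\Hpar(U,\mathfrak z)=0$. The monodromy in the torus is thus both finite and Zariski dense, and $\mathfrak z=0$.

Write the simply connected cover of $H^\circ$ as a product $\prod H_\alpha$ of simple groups with Lie algebras $\fh_\alpha$. A small open subgroup of the image of $\pi_1(U)$ lifts to this product. So there is a connected Galois cover $U'\to U$ on which $E$ comes from $H_\alpha$-local systems $\sigma_\alpha$ with Zariski dense pro-$\ell$ image and unipotent local monodromy. On $U'$, the local system $E$ is a sum of tensor products of representations of the $\sigma_\alpha$. It suffices to show that each $\sigma_\alpha$ is motivic.

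Let $U_\alpha$ be the intermediate cover corresponding to the stabilizer of $\fh_\alpha$. Then $\fh_\alpha$ is a local system on $U_\alpha$ whose direct image is a summand of $\fh$. Hence $\Hpar(U_\alpha,\fh_\alpha)=0$. By Proposition \ref{p:adjoint}, applied to $U'\to U_\alpha$, the local system $\fh_\alpha$ is motivic. Now apply Proposition \ref{p:lift} on $U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\sigma$ is irreducible, its monodromy group is reductive. Since its abelianization has finite order, the Lie algebra $\fh$ of this group is a direct summand of $\fg^{\on{der}}_\sigma$. The monodromy Lie algebra of any $\sigma_V$ is in turn a summand of $\fh$. Apply Theorem \ref{t:general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
By Proposition \ref{p:adjoint}, there are finitely many possibilities for the local system $\fg_\sigma$. Its bracket is determined up to a scalar by its invariant quadratic form and $3$-form. This leaves finitely many possibilities for the induced $G^{\on{ad}}$-local system. Two lifts to $G$ as in the theorem differ by a homomorphism $\pi_1(U)\to Z(G)$ that is everywhere unramified on $U'$, and there are finitely many of these.
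\end{proof}

\subsubsection{} We end with a consequence in higher dimension, where motivic local systems are defined in the same way.

\begin{cor}\label{c:family}
Let $Y\to T$ be a smooth family of geometrically connected curves over a smooth connected $k$-variety. Let $G$ be simple and adjoint, and let $\sigma$ be a $G$-local system on $Y$. Suppose that its restriction to the geometric generic fiber is rigid, with Zariski dense monodromy and quasi-unipotent local monodromy. Then $\sigma$ is motivic on $Y$.
\end{cor}

\begin{proof}
By Theorem \ref{t:main}, on the geometric generic fiber $\fg_\sigma$ is generically a summand of some $R^if_*\Ql$. After a Frobenius twist, $f$ is defined over a finite separable extension of $k(T)$. Spread it out over a dense open subset of the corresponding cover of $Y$. The fiberwise $\fg_\sigma$-isotypic component of $R^if_*\Ql$ has the form $\fg_\sigma\otimes M$, with $M\neq0$ pulled back from the base. Hence $\fg_\sigma\subset\on{End}(\fg_\sigma)\subset\on{End}(\fg_\sigma\otimes M)$ is motivic. Every irreducible representation of $G$ occurs in a tensor power of $\fg$.
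\end{proof}

\end{document}
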